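\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Sparse Induced Subgraphs without Claws and Paws\\ (A Dichotomy beyond Tameness)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A class of graphs is {\em tame} if its members have polynomially many minimal separators. By a theorem of Fomin, Todinca and Villanger, on a tame class one can find in polynomial time a heaviest induced subgraph of bounded treewidth with any fixed CMSO$_2$ property. These {\em sparse induced subgraph problems} include Independent Set, Feedback Vertex Set and Longest Induced Cycle. For classes defined by finitely many forbidden induced subgraphs, Gartland and Lokshtanov found seven families of obstructions that govern the number of minimal separators. We show that only two of them, the $k$-claws and the $k$-paws, govern the complexity of these problems.

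{\bf (i)} If such a class excludes a $k$-claw and a $k$-paw, then every sparse induced subgraph problem can be solved on it in time $n^{O(\log^2 n)}$. Otherwise Longest Induced Cycle is NP-hard on it.
{\bf (ii)} If the class also excludes a clique, then the running time is polynomial. For these classes we obtain a dichotomy between polynomial time and NP-hardness.
{\bf (iii)} Both algorithms also apply to graphs that exclude any fixed subdivided star as an induced minor.
\end{abstract}

\section{Introduction}\label{sec:intro}

A vertex set $S$ of a graph $G$ is a {\em minimal separator} if $G-S$ has two components in each of which every vertex of $S$ has a neighbor. A class is {\em tame} if its graphs have polynomially many minimal separators, and {\em feral} if infinitely many of its graphs have exponentially many. The interest in tameness is largely algorithmic. Building on work of Bouchitt\'e and Todinca~\cite{BT}, Fomin, Todinca and Villanger~\cite{FTV} solved the following problem in polynomial time on every tame class, for every fixed integer $r$ and every fixed formula $\varphi$ of counting monadic second-order logic (CMSO$_2$).
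\begin{quote}
Given a graph $G$ with integer vertex weights, find $F^*\subseteq F\subseteq V(G)$ such that $G[F]$ has treewidth at most $r$, $\varphi(F^*)$ holds in $G[F]$, and the weight of $F^*$ is maximum.
\end{quote}
We call these {\em sparse induced subgraph problems}. Examples are Maximum Weight Independent Set, Maximum Induced Forest (equivalently, Feedback Vertex Set), Maximum Induced Matching, Longest Induced Path and Longest Induced Cycle.

Call a class {\em finitely defined} if it is given by finitely many forbidden induced subgraphs. Gartland and Lokshtanov~\cite{GL} proved that the graphs of a finitely defined class have $n^{O(\log n)}$ minimal separators if, for some $k$, the class excludes seven families: $k$-thetas, $k$-prisms, $k$-pyramids, $k$-ladder-thetas, $k$-ladder-prisms, $k$-claws and $k$-paws. All other finitely defined classes are feral. Gajarsk\'y et al.~\cite{Gaj} improved the upper bound to a polynomial.

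A feral class defeats algorithms that list all minimal separators, but it need not be hard. So this classification leaves open the question that motivates it: {\em on which finitely defined classes are the sparse induced subgraph problems tractable?}

Partial answers are known. For graphs with no induced path $P_t$, Gartland et al.~\cite{GLPPR} solved all these problems in quasi-polynomial time, extending algorithms for Independent Set~\cite{GLpath,PPR}. Polynomial algorithms were given for $P_6$-free graphs~\cite{CMPPR} and for $P_7$-free graphs of bounded clique number~\cite{CCKPR}. Hajebi and Spirkl~\cite{HS}, improving on~\cite{CCLMS}, showed that excluding a $k$-claw, a $k$-paw {\em and a complete bipartite graph} bounds the tree-independence number, which gives polynomial algorithms for those classes. For Independent Set alone, excluding a $k$-claw gives time $n^{O(\log^{19}n)}$~\cite{GLMPPR}, and polynomial time if a complete bipartite graph is excluded too~\cite{CR}. Gartland and Lokshtanov conjectured that excluding any planar induced minor makes all sparse induced subgraph problems tractable (see~\cite{Gar}). Bonnet and Chang~\cite{BC} have since shown that Independent Set can be NP-hard under this restriction.

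We answer the question for all finitely defined classes. The answer is derived from a statement about induced minors. Let $S(q,t)$ be the tree that consists of a center and $q$ legs with $t$ vertices each.

\begin{theorem}\label{thm:star}
For all $q$ and $t$, every sparse induced subgraph problem can be solved in time $n^{O(\log^2 n)}$ on graphs that do not contain $S(q,t)$ as an induced minor.
\end{theorem}

A {\em $k$-claw} is the disjoint union of $k$ long subdivided claws. A {\em $k$-paw} is the disjoint union of $k$ triangles, each with three long pendant paths. Exact definitions are in Section~\ref{sec:prelim}. Of the seven obstructions to tameness, only these two cause hardness.

\begin{theorem}\label{thm:dich}
Let ${\cal F}$ be a finitely defined class. If ${\cal F}$ excludes the $k$-claw and the $k$-paw for some $k$, then every sparse induced subgraph problem can be solved on ${\cal F}$ in time $n^{O(\log^2n)}$. Otherwise Longest Induced Cycle is NP-hard on ${\cal F}$.
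\end{theorem}

The two cases are distinct unless all of NP has quasi-polynomial algorithms. The first case contains every finitely defined tame class, and many feral ones, such as the $P_t$-free graphs for $t\ge5$. It needs no assumption about complete bipartite graphs.

When the clique number is bounded we reach polynomial time.

\begin{theorem}\label{thm:starpoly}
For all $q$, $t$ and $s$, every sparse induced subgraph problem can be solved in polynomial time on $K_s$-free graphs that do not contain $S(q,t)$ as an induced minor.
\end{theorem}

\begin{theorem}\label{thm:dichpoly}
Let ${\cal F}$ be a finitely defined class that excludes some complete graph. If ${\cal F}$ excludes the $k$-claw and the $k$-paw for some $k$, then every sparse induced subgraph problem can be solved on ${\cal F}$ in polynomial time. Otherwise Longest Induced Cycle is NP-hard on ${\cal F}$.
\end{theorem}

In place of minimal separators we use {\em threshold sets}. Such a set consists of the vertices that are equal or adjacent to many terms of a short sequence of vertices. We show that for every solution there are balanced separators that consist of a constant number of threshold sets and contain a constant number of solution vertices. A recursion of logarithmic depth then gives Theorems~\ref{thm:star} and~\ref{thm:dich}. For Theorems~\ref{thm:starpoly} and~\ref{thm:dichpoly} we show that the recursion can forget all but a constant number of the separators it has used.

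Several ingredients have precedents. Bousquet, Lagoutte and Thomass\'e~\cite{BLT} combined linear programming duality with sampling to separate cliques from independent sets. Lemma~\ref{lem:spider} develops the argument of Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{PPR} that some vertex touches many short paths. Corollary~\ref{cor:ep}, and its use on the long paths leaving a set, parallel lemmas of~\cite{HS,CR} for graphs without large induced complete bipartite graphs. Balancing the boundary along with the size is standard for treewidth, and is also used in~\cite{GLPPR}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $n=|V(G)|\geq2$. We identify a vertex set with the subgraph it induces. We write $N[X]$ and $N(X)=N[X]-X$ for closed and open neighborhoods. Two sets {\em touch} if they intersect or are joined by an edge, and are {\em anticomplete} otherwise. A vertex $v$ touches whatever $\{v\}$ touches. Connected sets are non-empty. Constants may depend on $r$, $\varphi$ and the graph class, but not on $G$. Running times omit a factor polynomial in the bit length of the weights.

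A {\em partial solution} is a pair $(P,P^*)$ with $P^*\subseteq P\subseteq V(G)$. It is {\em feasible} if $G[P]$ has treewidth at most $r$ and satisfies $\varphi(P^*)$. Its restriction to $U$ is $(P\cap U,P^*\cap U)$. Number the vertices $v_1,\dots,v_n$. We redefine the weight of $(P,P^*)$ as $4^n$ times the weight of $P^*$, plus $4^{i-1}$ for each $v_i\in P$, plus another $4^{i-1}$ for each $v_i\in P^*$. This weight is additive over vertices, breaks all ties, and preserves strict inequalities.

Our algorithms only output feasible solutions, so in the analysis we assume that one exists. We call the heaviest one the {\em target}, and {\bf we denote it by $(F,F^*)$ throughout}. For a vertex set $U$ let $\partial U=F\cap N(U)$.

We use the following standard form of Courcelle's theorem. It incorporates the fact that treewidth at most $r$ is definable in CMSO$_2$.

\begin{lemma}[\cite{Cou}, see also \cite{FTV}]\label{lem:types}
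Fix $b$. Consider triples that consist of a graph of treewidth at most $r$, a marked vertex set, and a tuple of at most $b$ distinct vertices. One can assign to each triple, in polynomial time, one of a constant number of {\em types}, with the following property. If two triples of the same type are each glued to the same third triple along the tuples, then the two results are both feasible or both infeasible.
\end{lemma}

A sequence $\Pi$ of vertices is an {\em $\eps$-sample} of a probability distribution $\pi$ on $V(G)$ if its terms lie in the support of $\pi$ and, for every vertex $v$, the fraction of terms in $N[v]$ differs from $\pi(N[v])$ by at most $\eps$. Terms are always counted with multiplicity. A graph is {\em twin-free} if no two vertices have the same open neighborhood.

\begin{lemma}\label{lem:sample}
Every distribution has an $\eps$-sample of length $O(\eps^{-2}\log n)$. If $G$ is $K_s$-free and has no induced copy of a twin-free bipartite graph $H$, then the length can be bounded in terms of $\eps$, $s$ and $H$ alone.
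\end{lemma}

\begin{proof}
The first statement follows from Hoeffding's inequality and a union bound. For the second, by the theorem of Vapnik and Chervonenkis~\cite{VC} it suffices to bound the VC-dimension of the family of closed neighborhoods. By Ramsey's theorem there is $M\geq2$ such that any $M$ vertices of $G$ include $|V(H)|$ independent ones.

If the dimension is large enough, then some independent set $\{a_\sigma:\sigma\subseteq[M]\}$ of size $2^M$ is shattered. For $i\in[M]$ choose $y_i$ such that $a_\sigma\in N[y_i]$ exactly when $i\in\sigma$. The $y_i$ are distinct and differ from all the $a_\sigma$. Map one side of $H$ to independent vertices among the $y_i$, and map each vertex of the other side to the $a_\sigma$ for which $\sigma$ indexes its neighborhood. This gives an induced copy of $H$, a contradiction.
\end{proof}

We put $\lambda=\log_2n$ in Sections~\ref{sec:star} and~\ref{sec:finite}. In Section~\ref{sec:clique} the second statement of Lemma~\ref{lem:sample} applies, and we use all earlier lemmas with $\lambda=1$.

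A {\em threshold set of length $m$} is the set of vertices that touch at least $j$ terms of $\Pi$, for some integer $j$ and some sequence $\Pi$ of $m$ vertices. A set is {\em $c$-simple} if it is a union of at most $c$ sets, each a single vertex or a threshold set of length at most $c\lambda$. For fixed $c$, all $c$-simple sets can be listed in time $n^{O(\lambda)}$. A set is {\em $c$-cheap} if it is $c$-simple and contains at most $c$ vertices of $F$.

\subsection{Graph Definitions}

We follow~\cite{GL}. A {\em long claw} of arm length $k$ consists of three $k$-vertex paths that share one end. A {\em long paw} of arm length $k$ consists of three disjoint $k$-vertex paths and a triangle formed by one end of each. The {\em $k$-claw} and the {\em $k$-paw} are the disjoint unions of $k$ copies of these graphs.

Fix $q,t\geq2$. An {\em arm} of a connected set $X$ is an induced path on $t$ vertices, disjoint from $X$, in which the first vertex and no other has a neighbor in $X$. A graph is {\em slim} if no connected set has $q$ pairwise anticomplete arms. Contracting such a set gives $S(q,t)$, so graphs without this induced minor are slim. By considering shortest paths from $X$ we get the following fact.
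\begin{quote}
$(\ast)$\quad If a connected set $C$ touches $X$ and contains no arm of $X$, then every vertex of $C$ is at distance less than $t$ from $X$ in $G[X\cup C]$.
\end{quote}

\section{A Dynamic Program for a List of Separators}\label{sec:dp}

In this section we give the algorithm behind all four theorems. It receives an integer $b$ and a list ${\cal S}$ of vertex sets that includes $\emptyset$. A {\em region} is either $V(G)$ or a component of $G-S$ for some $S\in{\cal S}$. The later sections use the algorithm only through the three rules below.

\begin{lemma}\label{lem:dp}
For fixed $b$ there is an algorithm with running time polynomial in $n$ and $|{\cal S}|$ for which some vertex sets can be called {\em solved} so that the following hold.
\begin{itemize}
\item[(S1)] Sets disjoint from $F$ are solved, and subsets of solved sets are solved.
\item[(S2)] Let $U$ be a region and $S\in{\cal S}$, with $|\partial U|\le b$ and $|F\cap S\cap U|\le b$. If every component of $U-S$ is solved, then $U$ is solved.
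\item[(S3)] If $V(G)$ is solved, then the algorithm outputs the target.
\end{itemize}
\end{lemma}

\begin{proof}
Let ${\cal W}$ contain $\emptyset$, all singletons and all regions. For each region $U$ and $S\in{\cal S}$, list the components of $U-S$ as $C_1,C_2,\dots$. Add to ${\cal W}$ all sets $C_i$, all sets $C_1\cup\dots\cup C_i$, and all sets $(U-S)\cup X$ with $X\subseteq U$ and $|X|\le b$.

The algorithm keeps a table with an entry for each $W\in{\cal W}$, each set $A$ of at most $2b$ vertices outside $W$, and each type $\tau$. A partial solution $(P,P^*)$ {\em fits} this entry if $P\subseteq W$, the graph $G[P\cup A]$ has treewidth at most $r$, and $(G[P\cup A],P^*,A)$ has type $\tau$. Here $A$ is listed in the order of the vertex numbers. Fitting can be tested in polynomial time by~\cite{Bod} and Lemma~\ref{lem:types}. Each entry stores at most one partial solution. In addition, all partial solutions with at most one vertex are stored at all times.

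In one round, the algorithm considers any two stored partial solutions and any two disjoint sets $W_1,W_2\in{\cal W}$. It takes the union of the restriction of the first to $W_1$ and the restriction of the second to $W_2$, and offers this union to every entry that it fits. An entry keeps the heaviest offer it has ever received. After $|{\cal W}|+1$ rounds the algorithm outputs the heaviest feasible stored solution.

Let $W\in{\cal W}$ satisfy $|\partial W|\le2b$. The restriction of the target to $W$ fits an entry $(W,\partial W,\tau)$, and it is the heaviest partial solution that does. Indeed, all neighbors of $W$ in $F-W$ lie in $\partial W$, so by Lemma~\ref{lem:types} a heavier one could be substituted into the target. Call $W$ {\em correct} once this restriction has been offered. From then on it stays stored.

Consider a round in which no new set becomes correct. Call a partial solution {\em permanent} if it has at most one vertex, or is the restriction of the target to a set that is correct at this time. Call $U$ solved if some permanent solution has the same restriction to $U$ as the target. Then (S1) and (S3) hold.

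For (S2), let $F\cap S\cap U=\{x_1,\dots,x_j\}$ and consider the sets
\[
C_1,\quad C_1\cup C_2,\quad\dots,\quad U-S,\quad (U-S)\cup\{x_1\},\quad\dots,\quad (U-S)\cup\{x_1,\dots,x_j\},\quad U.
\]
Each set $W$ in this list has $\partial W\subseteq\partial U\cup\{x_1,\dots,x_j\}$. By induction along the list, the restriction of the target to $W$ is offered in our round. Since no new set becomes correct, $W$ was correct already. In particular $U$ is solved.
\end{proof}

\section{Subdivided Star Induced Minor Free Graphs}\label{sec:star}

This section proves Theorem~\ref{thm:star}. Lemma~\ref{lem:hit} and its two corollaries hold in all graphs. They say that small sets which often touch can be hit by a cheap set. Lemma~\ref{lem:spider} supplies such sets in slim graphs. Together with Lemma~\ref{lem:layer} this gives cheap balanced separators in Lemma~\ref{lem:balanced}. The only property of $F$ that we use is that $G[F]$ is $r$-degenerate.

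\begin{lemma}\label{lem:sparse}
Let $\nu$ be a distribution on $F$ that gives each vertex probability at most $\delta/(2r+2)$. Then at most $2r/\delta$ vertices $x\in F$ satisfy $\nu(N[x])>\delta$.
\end{lemma}

\begin{proof}
Orient $G[F]$ with out-degrees at most $r$. A vertex and its out-neighbors have measure at most $\delta/2$. The measures of all in-neighborhoods sum to at most $r$, so at most $2r/\delta$ of them exceed $\delta/2$.
\end{proof}

A {\em bundle} is a non-empty finite sequence of non-empty vertex sets, called its {\em legs}. A set {\em hits} a bundle if it intersects one of the legs. A distribution on bundles defines a {\em random leg}: draw a bundle, and then one of its legs uniformly. Whenever a distribution on bundles is given, $Q$ and $Q'$ denote two independent random legs.

The sets $\Lambda$ and $D$ and the function $f$ in the next lemma are needed only in Section~\ref{sec:clique}.

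\begin{lemma}\label{lem:hit}
For every integer $R\ge1$, every $\eps\in(0,1)$ and every function $f:(0,1)\to(0,1)$ there are $\theta_1,\theta_2\in(0,1)$ and $c$ such that the following holds. Let $\Lambda,D\subseteq V(G)$, and let ${\cal O}$ be a finite family of bundles whose legs have at most $R$ vertices. Suppose that for every distribution on ${\cal O}$,
\begin{equation}\label{eq:touch}
\Pr[Q\text{ touches }Q'\cap D]\ge\eps\qquad\text{or}\qquad \Pr[z\text{ touches }Q]\ge\eps\ \text{ for some }z\in\Lambda .
\end{equation}
Then there are a set $X\subseteq\Lambda$ and sequences $\Pi_1,\Pi_2$ of vertices of $D$, each of size at most $c\lambda$ and possibly empty, with these properties.
\begin{itemize}
\item[(a)] For $i=1,2$, at most $c$ vertices of $F\cap D$ touch more than $f(\theta_i)|\Pi_i|$ terms of $\Pi_i$.
\item[(b)] Every bundle in ${\cal O}$ has a leg with a vertex that touches $X$, or touches more than $\theta_i|\Pi_i|$ terms of $\Pi_i$ for some $i$.
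\end{itemize}
\end{lemma}

\begin{proof}
Put $\theta_1=\eps/(2R^2)$, $\delta=f(\theta_1)/2$, $\theta_2=\eps\delta/(2R)$ and $M=\lceil(4r+4)/f(\theta_2)\rceil$. For a distribution $\pi$ on vertices and a bundle $\sigma$, let $\pi[\sigma]$ be the average of $\pi(N[L])$ over the legs $L$ of $\sigma$. Define three polytopes of distributions, possibly empty, and three numbers.
\begin{itemize}
\item ${\cal P}_1$ consists of the distributions $\pi$ on $D$ for which the average of $\pi(N[x])$ over any $M$ distinct vertices $x\in F\cap D$ is at most $\delta$. Let $\tau_1=\eps/R$.
\item ${\cal P}_2$ consists of the distributions on $F\cap D$ that give each vertex probability at most $1/M$. Let $\tau_2=\eps\delta$.
\item ${\cal P}_3$ consists of all distributions on $\Lambda$. Let $\tau_3=\eps$.
\end{itemize}

We claim that for every distribution on ${\cal O}$ there are $i$ and $\pi\in{\cal P}_i$ with $\mathbb E\,\pi[\sigma]\ge\tau_i$. Suppose that this fails for $i=2$ and $i=3$. The failure for $i=3$ and~\eqref{eq:touch} show that $Q$ touches $Q'\cap D$ with probability at least $\eps$. Let $\pi$ be the law of a uniformly random vertex of $Q'\cap D$, conditioned on this set being non-empty. Then $\mathbb E\,\pi[\sigma]\ge\eps/R$, and $\pi(N[x])\le\Pr[x\text{ touches }Q']/\eps$ for every $x$. The failure for $i=2$ shows that $\Pr[x\text{ touches }Q']$ averages less than $\eps\delta$ over any $M$ vertices of $F\cap D$. Hence $\pi\in{\cal P}_1$, which proves the claim.

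By the minimax theorem, some convex combination of functions $\sigma\mapsto\pi_i[\sigma]/\tau_i$, with one $\pi_i\in{\cal P}_i$ for each index $i$ that occurs, is at least $1$ on every bundle. So every bundle has $\pi_i[\sigma]\ge\tau_i$ for some $i$. It then has a leg with a vertex $v$ such that $\pi_i(N[v])\ge\tau_i/R$. For $i=1,2,3$ this bound equals $2\theta_1$, $2\theta_2$ and $\eps/R$.

Fewer than $M$ vertices $x\in F\cap D$ have $\pi_1(N[x])>f(\theta_1)/2$. By Lemma~\ref{lem:sparse}, at most $4r/f(\theta_2)$ have $\pi_2(N[x])>f(\theta_2)/2$. For $i=1,2$ let $\Pi_i$ be a sample of $\pi_i$ with error $\min(\theta_i,f(\theta_i))/2$. Let $X$ be the set of terms of an $\eps/(2R)$-sample of $\pi_3$. If an index does not occur, take the empty sequence. Then (a) and (b) hold, and Lemma~\ref{lem:sample} bounds the sizes.
\end{proof}

\begin{corollary}\label{cor:hit}
For all $R$ and $\eps>0$ there is $c$ such that the following holds. Let ${\cal O}$ be a finite family of bundles with legs of size at most $R$. If $\Pr[Q\text{ touches }Q']\ge\eps$ for every distribution on ${\cal O}$, then some $c$-cheap set hits every bundle of ${\cal O}$.
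\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:hit} with $D=V(G)$, $\Lambda=\emptyset$ and $f(\theta)=\theta$. Take the union of the two threshold sets in (b).
\end{proof}

\begin{corollary}\label{cor:ep}
For all $R$ and $h$ there is $c$ such that the following holds. If a family of non-empty sets of size at most $R$ has no $h$ pairwise anticomplete members, then some $c$-cheap set intersects all its members.
\end{corollary}

\begin{proof}
View the members as bundles with one leg. Among $h$ independent random legs some two touch, so $\Pr[Q\text{ touches }Q']\ge1/h^2$.
\end{proof}

For the rest of the section $G$ is slim. By Corollary~\ref{cor:ep} we can fix, for every connected set $X$, an $O(1)$-cheap set $B(X)$ that intersects every arm of $X$. We write $B(p)$ for $B(\{p\})$.

Let $p_1,\dots,p_m$ be vertices, not necessarily distinct. An {\em $\ell$-spider} on these points is a bundle $(Q_j)_{j\in J}$ with $J\subseteq[m]$ and $|J|=\ell$, together with a {\em root} $w$, such that each $Q_j$ is connected and contains $w$ and $p_j$.

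\begin{lemma}\label{lem:spider}
For every $\eta>0$ there is $\eps\in(0,1)$ such that, whenever $\ell\ge\eta m$, every distribution on $\ell$-spiders satisfies $\Pr[Q\text{ touches }Q']\ge\eps$.
\end{lemma}

\begin{proof}
Suppose that a distribution $\mu$ violates this. Write $J(\sigma)$ and $Q_j(\sigma)$ for the index set and the legs of a spider $\sigma$. Let $\rho(j)$ be the $\mu$-probability that $j\in J(\sigma)$.

A {\em step} from $\sigma$ chooses $j\in J(\sigma)$ uniformly, and then draws $\sigma'$ from $\mu$ conditioned on $j\in J(\sigma')$. If $\sigma$ has law $\mu$, then a triple $(\sigma,j,\sigma')$ with $j\in J(\sigma)\cap J(\sigma')$ has probability
\begin{equation}\label{eq:step}
\frac{\mu(\sigma)\,\mu(\sigma')}{\ell\,\rho(j)} .
\end{equation}
This is symmetric in $\sigma$ and $\sigma'$. So $\sigma'$ has law $\mu$, and each of $Q_j(\sigma)$ and $Q_j(\sigma')$ is distributed as a random leg. Their union is connected and contains both roots. We call it the {\em link} of the step.

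Place a spider drawn from $\mu$ at the center of the tree $S(q,t+1)$, and make a step along every edge, moving outwards. Let $e_1$ and $e_2$ be edges with no common end, and let $e$ be an edge between them. The index $j$ chosen at $e$ has $\rho(j)<\sqrt\eps$ with probability at most $m\sqrt\eps/\ell\le\sqrt\eps/\eta$. Outside this event, summing~\eqref{eq:step} over $j$ shows that the joint law of the spiders at the ends of $e$ is at most $\eps^{-1/2}$ times $\mu\times\mu$. Given these two spiders, the two sides of $e$ are independent of each other and of $j$. By symmetry, each side is generated by steps from its own spider. Under $\mu\times\mu$ the links of $e_1$ and $e_2$ would therefore be independent, and would touch with probability less than $4\eps$. So they touch with probability at most $\sqrt\eps/\eta+4\sqrt\eps$.

If $\eps$ is small enough, there is thus an outcome in which any two edges with no common end have anticomplete links. Let $L_{a,1},\dots,L_{a,t+1}$ be the links along the $a$th leg of the tree. Put $X=\bigcup_aL_{a,1}$ and $C_a=L_{a,2}\cup\dots\cup L_{a,t+1}$. These sets are connected, each $C_a$ touches $X$, and the sets $C_a$ are pairwise anticomplete.

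Among the links that form $C_a$, only $L_{a,2}$ touches $X$, and only consecutive ones touch each other. By induction on $h\ge1$, a vertex of $C_a$ at distance at most $h$ from $X$ in $G[X\cup C_a]$ lies in no link $L_{a,i}$ with $i>h+1$. So the vertices of $L_{a,t+1}$ are at distance at least $t$. By $(\ast)$ each $C_a$ contains an arm of $X$. This contradicts slimness.
\end{proof}

A {\em ring} of a connected set $X$ in a set $D$ is the union of a maximal family of pairwise anticomplete arms of $X$ contained in $D$. It has fewer than $qt$ vertices, and it touches every arm of $X$ contained in $D$. If $D$ is connected, its {\em layers} $L_0,L_1,\dots$ are the sets of vertices at distance $0,1,\dots$ in $G[D]$ from some fixed vertex. We write $L_{\le i}=L_0\cup\dots\cup L_i$.

\begin{lemma}\label{lem:layer}
Every layer of a connected set $D$ is covered by at most $qt$ balls of radius $t$ in $G[D]$.
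\end{lemma}

\begin{proof}
For $i<t$ one ball covers $L_i$. For $i\ge t$, every vertex of $L_i$ is the last vertex of an arm of $L_{\le i-t}$ in $D$. This arm touches a fixed ring of $L_{\le i-t}$ in $D$. So the balls centered at the ring vertices cover $L_i$.
\end{proof}

\begin{lemma}\label{lem:balanced}
There is $c$ such that for every $Z\subseteq V(G)$ there is a $c$-cheap set $S$ for which each component of $G-S$ contains at most $\frac34|Z|$ vertices of $Z$.
\end{lemma}

\begin{proof}
Assume $Z\ne\emptyset$ and put $\eta=1/(2qt^2)$. Consider all $\lceil\eta|Z|\rceil$-spiders on the points of $Z$ whose legs have at most $t+1$ vertices. By Lemma~\ref{lem:spider} and Corollary~\ref{cor:hit}, an $O(1)$-cheap set $S_1$ hits all of them. So every ball of radius $t$ in $G-S_1$ contains fewer than $\eta|Z|$ vertices of $Z$.

We may assume that some component $D$ of $G-S_1$ contains more than $\frac34|Z|$ vertices of $Z$. By Lemma~\ref{lem:layer}, each layer of $D$ contains at most $|Z|/(2t)$ of them. Let $i$ be least such that $X=L_{\le i}$ contains at least $|Z|/4$ of them. Then $L_{\le i+t-1}$ contains at most $\frac34|Z|$ of them.

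Put $S=S_1\cup B(X)$. By $(\ast)$, a component of $D-S$ either lies in $L_{\le i+t-1}$ or is disjoint from $X$. In both cases it satisfies the bound. The components outside $D$ contain fewer than $|Z|/4$ vertices of $Z$ in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Take $c$ from Lemma~\ref{lem:balanced}. Put $b=8c$ and $d=\lfloor\log_{4/3}n\rfloor+1$. Let ${\cal S}$ consist of all unions of at most $2d$ sets that are $c$-simple. Then $|{\cal S}|=n^{O(\log^2n)}$. We run the algorithm of Lemma~\ref{lem:dp}.

We prove the following by downward induction on $i\le d$. If $U$ is a component of the graph obtained by deleting at most $2i$ sets that are $c$-simple, and if $|U|\le(3/4)^in$ and $|\partial U|\le b$, then $U$ is solved. For $i=d$ there is no such $U$.

For $i<d$, let $S$ be the union of the two sets that Lemma~\ref{lem:balanced} gives for $Z=U$ and for $Z=\partial U$. Let $C$ be a component of $U-S$. Then $|C|\le\frac34|U|$. Every vertex of $\partial C$ either lies in $F\cap S$, or lies in $\partial U$ and in the same component of $G-S$ as $C$. Hence $|\partial C|\le2c+\frac34b=b$, and $C$ is solved by induction. By (S2), $U$ is solved.

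For $i=0$ we find that every component of $G$ is solved. By (S2) with $S=\emptyset$, so is $V(G)$. By (S3), the algorithm outputs the target.
\end{proof}

Applied to subsets of $F$, Lemma~\ref{lem:balanced} also shows that $r$-degenerate slim graphs have bounded treewidth. So the bound on the treewidth of the solution can be replaced by a bound on its degeneracy, as in~\cite{GLPPR}. This covers Maximum Induced Planar Subgraph, for example.

\section{Finite Forbidden Induced Subgraphs}\label{sec:finite}

This section proves Theorem~\ref{thm:dich}. Lemma~\ref{lem:three} lets us make the input slim by deleting a cheap set, and Lemma~\ref{lem:hard} gives the hardness. Both use standard arguments.

\begin{lemma}\label{lem:three}
Let $k\ge2$. A graph with no induced long claw or long paw of arm length $k$ is slim for $q=3$ and $t=k$.
\end{lemma}

\begin{proof}
Suppose that $X$ has three pairwise anticomplete arms. Within the union of $X$ and these arms, take a minimal connected set $M$ that contains the three last vertices. We call them the {\em ends}. Then $M$ contains the three arms, and the ends have degree one in it.

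By minimality, every other vertex $v$ is a cut vertex of $M$, and every component of $M-v$ contains an end. So the block-cut tree of $M$ has exactly three leaves, and it is a subdivided claw. A block with at least three vertices consists of cut vertices. It is therefore a triangle, and is the branching node of this tree.

Thus $M$ is a subdivided claw, or a triangle with three pendant paths. None of the last $k-1$ vertices of an arm has degree three. So $M$ contains a long claw or a long paw of arm length $k$.
\end{proof}

\begin{lemma}\label{lem:hard}
If a finitely defined class ${\cal F}$ contains all $k$-claws or all $k$-paws, then Longest Induced Cycle is NP-hard on ${\cal F}$.
\end{lemma}

\begin{proof}
Let $h\ge3$ bound the number of vertices of the forbidden graphs. Given a cubic graph $\Gamma$, let $\Gamma'$ be obtained by subdividing every edge $h$ times. Every induced subgraph of $\Gamma'$ on at most $h$ vertices is an induced subgraph of the $h$-claw. Every such subgraph of the line graph $L(\Gamma')$ is an induced subgraph of the $h$-paw. So ${\cal F}$ contains $\Gamma'$ for every $\Gamma$, or contains $L(\Gamma')$ for every $\Gamma$.

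All cycles of $\Gamma'$ are induced. The induced cycles of $L(\Gamma')$ other than triangles are the edge sets of the cycles of $\Gamma'$. Hence each of the two graphs has an induced cycle on at least $(h+1)|V(\Gamma)|$ vertices exactly when $\Gamma$ is Hamiltonian. This is NP-hard to decide~\cite{GJT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
The $(k+1)$-claw contains the $k$-claw, and likewise for paws. So if there is no $k$ for which ${\cal F}$ excludes both, Lemma~\ref{lem:hard} applies.

Otherwise take such a $k\ge3$ and let $G\in{\cal F}$. Among the sets that induce a long claw or long paw of arm length $k$, no $2k$ are pairwise anticomplete. By Corollary~\ref{cor:ep}, for a constant $c'$, some $c'$-cheap set $S_0$ intersects all of them. By Lemma~\ref{lem:three}, $G'=G-S_0$ is slim.

Form the list from the proof of Theorem~\ref{thm:star} in the graph $G$, and add the union of each of its members with each $c'$-simple set. Run the algorithm of Lemma~\ref{lem:dp} on $G$ with this list and with $b+c'$ in place of $b$.

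Every simple set of $G'$ is the intersection of $V(G')$ with a simple set of $G$. So the components that arise in the proof of Theorem~\ref{thm:star} for $G'$ are regions of $G$. Each has at most $c'$ more neighbors in $F$ than it has within $G'$. That proof uses only (S2) and the degeneracy of the solution. Carried out in $G'$ with $F-S_0$, it shows that every component of $G'$ is solved. By (S2) with $S=S_0$, the set $V(G)$ is solved.
\end{proof}

\section{Graphs With Bounded Clique Size}\label{sec:clique}

This section proves Theorems~\ref{thm:starpoly} and~\ref{thm:dichpoly}. Until the last proof, $G$ is slim and $K_s$-free. Since $S(q,t)$ is twin-free and bipartite, we may take $\lambda=1$. Scott~\cite{Sco} proved that $K_s$-free graphs with no induced subdivision of a fixed tree have bounded chromatic number. So we fix a proper coloring of $G$ with a constant number $\chi$ of colors.

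We must show that regions described by a constant number of simple sets suffice. To each simple set in use we attach a connected set, called a terminal, that lies outside the current part of the graph. With many terminals, Lemma~\ref{lem:spider} lets us split this part so that each piece needs at most half of them. Terminals occur only in the analysis. Lemmas~\ref{lem:isolate} and~\ref{lem:cut} create them, Lemma~\ref{lem:glue} relates them to the algorithm, and Lemma~\ref{lem:main} keeps their number bounded.

\begin{lemma}\label{lem:isolate}
There is a function $f:(0,1)\to(0,1)$ with $f(\theta)\le\theta$ such that for all $\theta$ and $c'$ there is $c$ with the following property. Let $D\subseteq V(G)$ and let $\Pi$ be a sequence of $m\le c'$ vertices. Let $H$ be the set of vertices that touch more than $f(\theta)m$ terms, and suppose that $|H\cap F\cap D|\le c'$. Then there is a $c$-simple set $S$ with $|S\cap F\cap D|\le c$ such that $S$ contains $H$, $S$ contains $B(p)$ for every term $p$, and each component of $D-S$ touches at most $\theta m$ terms.
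\end{lemma}

\begin{proof}
Let $\eps$ be given by Lemma~\ref{lem:spider} for $\eta=\theta/\chi$, and put $f(\theta)=\eps\eta/(4t)$. We may assume $m\ge1$. Let $\Pi=(p_1,\dots,p_m)$ and $\ell=\lceil\eta m\rceil$. Consider the bundles $(Q_j)_{j\in J}$ in which $|J|=\ell$, all $p_j$ with $j\in J$ have one color, and the $Q_j$ are paths in $D-H$ with a common first vertex, such that $Q_j$ has at most $t$ vertices and touches $p_j$.

Take any distribution on these bundles, and condition it on a color of probability at least $1/\chi$. Let $p$ and $p'$ be the terms that belong to $Q$ and $Q'$. By Lemma~\ref{lem:spider}, $Q\cup\{p\}$ touches $Q'\cup\{p'\}$ with probability at least $\eps$. The leg $Q$ touches at most $tf(\theta)m$ terms, so $p'$ touches $Q$ with probability at most $tf(\theta)/\eta=\eps/4$. The same holds for $p$ and $Q'$. If $p$ touches $p'$, then $p=p'$ because they have the same color, and so $p'$ touches $Q$. Hence $Q$ touches $Q'$ with probability at least $\eps/2$. Without the conditioning, the probability is at least $\eps/(2\chi^2)$.

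By Corollary~\ref{cor:hit}, an $O(1)$-cheap set $S'$ hits all these bundles. Put $S=H\cup S'\cup\bigcup_jB(p_j)$. Suppose that a component $C$ of $D-S$ touches more than $\theta m$ terms. Then $\ell$ of these terms have the same color. Fix $w\in C$. For each such term $p$, by $(\ast)$, the set $C$ contains a path with at most $t$ vertices that starts at $w$ and touches $p$. These paths form a bundle that avoids $S'$, a contradiction.
\end{proof}

A {\em terminal} is a connected set $T$ with a {\em center} $p\in T$ such that every vertex of $T$ is at distance less than $t$ from $p$ in $G[T]$. Its {\em body} is $T-\{p\}$, and it is {\em trivial} if the body is empty.

A {\em $c$-frame} of a connected set $D$ is a set of terminals that are anticomplete to $D$, each with a {\em base} $S_T$, such that:
\begin{itemize}
\item[(F1)] every vertex of $N(D)-F$ lies in $N(T)\cap S_T$ for some terminal $T$;
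\item[(F2)] each base is $(c+1)$-simple, contains the closed neighborhood of the center of its terminal, and contains at most $c$ vertices of $F\cap D$;
\item[(F3)] two distinct terminals that are both trivial or both non-trivial have distinct centers.
\end{itemize}
The {\em items} of the frame are its terminals and the vertices of $\partial D$. Its {\em size} is the number of items.

A {\em $c$-cut} of such a set $D$ is a triple $(S,C,Z)$ with the following properties. The set $S$ is $c$-simple and has at most $c$ vertices in $F\cap D$. The set $C$ is a component of $D-S$. The set $Z$ consists of at most $c$ vertices that do not touch $C$, each of which lies in $D$, in $\partial D$ or in a terminal. Finally, $B(p)\subseteq S$ for every $p\in Z\cap N[D]$.

For $p\in Z$, let $T(p)$ be the component of $G[(D-S)\cup\{p\}]$ that contains $p$. The set $C$ is a different component of this graph, so it is anticomplete to $T(p)$. The {\em child} of the cut is the component $D'$ of $D-\bigcup_{p\in Z}N[T(p)]$ that contains $C$. It may be larger than $C$. It is anticomplete to $Z$.

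\begin{lemma}\label{lem:cut}
Add to a $c$-frame of $D$ the terminals $T(p)$ of a $c$-cut, with centers $p$ and bases $S\cup N[p]$. (A trivial terminal that is already present is not added again.) The result is a $c$-frame of the child $D'$, with at most $2c$ new items. Every vertex of $N(D')\cap D$ lies in $N(T(p))\cap S$ for some $p\in Z$.
\end{lemma}

\begin{proof}
If $p\notin N[D]$ then $T(p)=\{p\}$. Otherwise $T(p)-\{p\}$ avoids $B(p)$, so $T(p)$ is a terminal by $(\ast)$. Each $T(p)$ is anticomplete to $D'$.

A vertex of $N(D')\cap D$ lies in some $N[T(p)]$. It is not in $T(p)$, since it has a neighbor in $D'$. So it lies in $N(T(p))\cap D\subseteq S$. All other vertices of $N(D')$ lie in $N(D)$. This gives (F1) and the last statement, and shows that $\partial D'-\partial D$ has at most $c$ vertices. Property (F2) holds because $N[p]$ is disjoint from $D'$. Property (F3) holds because the old terminals are disjoint from $N[D]$.
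\end{proof}

Constants $c$ and $\kappa$ will be chosen in Lemma~\ref{lem:main}. Put $b=(2\kappa+1)(c+1)$, and run the algorithm of Lemma~\ref{lem:dp} with the list of all $b$-simple sets. Call a set $D$ {\em settled} if every region $U\subseteq D$ with $|\partial U|\le b$ is solved.

\begin{lemma}\label{lem:glue}
Let $D$ have a $c$-frame of size at most $2\kappa$. Let $S$ be $c$-simple with $|S\cap F\cap D|\le c$. If every component of $D-S$ lies in a settled set, then $D$ is settled.
\end{lemma}

\begin{proof}
Let $S_D$ be the union of $\partial D$ and all bases. It is $2\kappa(c+1)$-simple and contains $N(D)$. So each component $E$ of $D-S_D$ is a region, and $|\partial E|\le2\kappa(c+1)$.

Each component $C$ of $E-S$ is a component of $G-(S_D\cup S)$ and has $|\partial C|\le b$. It lies in a settled set, so it is solved. By (S2), $E$ is solved.

Now let $U\subseteq D$ be any region with $|\partial U|\le b$. Every component of $U-S_D$ lies in some such $E$, so it is solved by (S1). By (S2), $U$ is solved.
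\end{proof}

\begin{lemma}\label{lem:main}
There are constants $c$, $\kappa$ and $\eps>0$ such that a connected set $D$ is settled whenever it has a $c$-frame of size at most $\kappa$ with the following property.
\begin{itemize}
\item[(F4)] Each vertex in the body of a terminal touches at most $\eps\kappa$ items other than trivial terminals.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\beta=1/(80qt^2)$ and $\eta=\beta/(3\chi^2)$. Let $\eps_0$ be given by Lemma~\ref{lem:spider} for $\eta$, and put $\eps=\eps_0\eta/(8t)$. The three cuts below have parameters bounded in terms of these constants, independently of $\kappa$. Let $c$ be a common bound. Finally, let $\kappa$ be large enough in terms of all of the above.

We use induction on $|D|$. Throughout the proof, {\em old} refers to the given frame of $D$, and $A=\partial D$. We make three successive cuts, with children $D\supseteq D_0\supseteq D_1\supseteq D_2$. In each step we first choose the set $S$, and then give a cut for every component $C$. By Lemmas~\ref{lem:cut} and~\ref{lem:glue}, it suffices to show that every set $D_2$ that arises is settled.

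\medskip\noindent{\em Step 1: removing vertices with many neighbors in $A$.}
Call $v\in D$ {\em crowded} if it has more than $\eps\kappa/2$ neighbors in $A$. If no vertex is crowded, put $D_0=D$. Otherwise $|A|>\eps\kappa/2$. Put $\theta=\eps/4$, and let $\Pi$ be an $f(\theta)/2$-sample of the uniform distribution on $A$. Since $|A|\le\kappa$, a crowded vertex touches more than $\theta|\Pi|$ terms. Since $\kappa$ is large, Lemma~\ref{lem:sparse} shows that at most $4r/f(\theta)$ vertices of $F$ touch more than $f(\theta)|\Pi|$ terms.

Let $S$ be given by Lemma~\ref{lem:isolate}. It contains every crowded vertex. For a component $C$ of $D-S$, let $Z$ consist of the terms that do not touch $C$. Every crowded vertex has a neighbor in $Z$. So the child $D_0$ has no crowded vertex, and neither do the bodies of the new terminals.

\medskip\noindent{\em Step 2: moving the old items far apart.}
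For an old terminal $T$ let $Y_T=(N(D)-F)\cap N(T)\cap S_T$. For $a\in A$ let $Y_a=\{a\}$, and regard $a$ as its own center.

A {\em route} from $w\in D_0$ to an old item $i$ consists of a path in $D_0$ that starts at $w$ and has at most $2t$ vertices, together with a neighbor $y\in Y_i$ of the last vertex. The {\em leg} of the route is the path if $i\in A$, and is the path together with $y$ if $i$ is a terminal. The {\em kind} of the route records three things: whether $i$ is a vertex of $A$, a trivial terminal or a non-trivial terminal; the color of the center of $i$; and the color of $y$. There are at most $3\chi^2$ kinds.

Put $\ell=\lceil\eta\kappa\rceil$. Let ${\cal O}$ consist of the bundles formed by the legs of $\ell$ routes of one kind, from one vertex to $\ell$ distinct old items. Let $\Lambda$ be the union of the old terminals. We verify~\eqref{eq:touch} for ${\cal O}$, $\Lambda$ and $D_0$, with the constant $\eps_0/(72t\chi^4)$. Given a distribution on ${\cal O}$, condition it on a kind of probability at least $1/(3\chi^2)$. It then suffices to verify~\eqref{eq:touch} with the constant $\eps_0/(8t)$.

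Give each leg $Q$ an extension $Q^+$. For an item $a\in A$ let $Q^+=\{a\}$. For a terminal $T$ let $Q^+$ be a path in $T$, with at most $t$ vertices, from a neighbor of $y$ to the center. The extended bundles are $\ell$-spiders on the centers of the old items. By Lemma~\ref{lem:spider}, $Q\cup Q^+$ touches $Q'\cup Q'^+$ with probability at least $\eps_0$. Note that a random leg belongs to any given item with probability at most $1/\ell$.

Suppose first that the items lie in $A$. No vertex of $Q$ is crowded, so $Q'^+$ touches $Q$ with probability at most $t\eps\kappa/\ell\le\eps_0/8$, and symmetrically. If $Q^+$ touches $Q'^+$ then they are equal, because they have the same color, and so $Q'^+$ touches $Q$. Hence $Q$ touches $Q'\subseteq D_0$ with probability at least $3\eps_0/4$.

Suppose now that the items are terminals. If $Q^+$ touches $Q'^+$, then either the centers touch, or a body vertex on one extension touches the other terminal. In the first case the terminals are equal, by the coloring and (F3). In the second case both are non-trivial and (F4) applies. So this event has probability at most $1/\ell+2t\eps\kappa/\ell\le\eps_0/2$.

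Next, if $Q$ touches $Q'$, then $Q$ touches $Q'\cap D_0$ or $Q'$ touches $Q\cap D_0$. Indeed, if their vertices $y$ and $y'$ touch, then $y=y'$ by the coloring, and $y'$ has a neighbor in $Q'\cap D_0$. Finally, $Q'^+$ consists of at most $t$ vertices of $\Lambda$ and is independent of $Q$. Therefore
\[
2\Pr[Q\text{ touches }Q'\cap D_0]+2t\max_{z\in\Lambda}\Pr[z\text{ touches }Q]\ \ge\ \eps_0/2 ,
\]
and~\eqref{eq:touch} follows.

Apply Lemma~\ref{lem:hit} with $R=2t+1$ and the function $f$ of Lemma~\ref{lem:isolate}. We obtain $X\subseteq\Lambda$ and sequences $\Pi_1,\Pi_2$ in $D_0$. By property (a), Lemma~\ref{lem:isolate} applies to $D_0$, $\Pi_i$ and $\theta_i$ for $i=1,2$. Let $S$ be the union of the two sets it gives. For a component $C$ of $D_0-S$, let $Z_1$ consist of $X$ and all terms of $\Pi_1$ and $\Pi_2$ that do not touch $C$. At most $\theta_i|\Pi_i|$ terms of $\Pi_i$ touch $C$. So by property (b), $N[Z_1]$ hits every bundle of ${\cal O}$. Let $D_1$ be the child of the cut $(S,C,Z_1)$.

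Put $Y'_T=Y_T-N[Z_1]$ for each old terminal $T$, and $Y'_a=\{a\}$ for $a\in A$. Let $N_i$ be the set of vertices of $D_1$ with a neighbor in $Y'_i$. Say that the old item $i$ is {\em near} $w\in D_1$ if $N_i$ is at distance less than $2t$ from $w$ in $G[D_1]$. In that case there is a route from $w$ to $i$ whose leg avoids $N[Z_1]$. Fewer than $\ell$ items have such a route of any one kind. Hence
\begin{equation}\label{eq:near}
\text{fewer than $\beta\kappa$ old items are near any vertex of $D_1$.}
\end{equation}

\medskip\noindent{\em Step 3: cutting along layers.}
Let $X_T=T\cup Y'_T$ for an old terminal $T$, and $X_a=\{a\}$ for $a\in A$. Each $X_i$ is connected, and its neighborhood in $D_1$ is $N_i$. Fix a ring of $X_i$ in $D_1$, and call its vertices the {\em marks} of $i$. Every mark of $i$ is at distance less than $t$ from $N_i$ in $G[D_1]$.

Fix layers $L_0,L_1,\dots$ of $D_1$. The {\em load} of a layer is the number of old items with a mark in it. The total load is at most $qt\kappa$. By Lemma~\ref{lem:layer} and~\eqref{eq:near}, each layer has load at most $qt\beta\kappa=\kappa/(80t)$.

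Group the layers into consecutive {\em blocks}, closing a block as soon as its load reaches $\kappa/20$. There are at most $20qt+1$ blocks, and each has load at most $\kappa/10$. Every block but the last has at least $4t$ layers. For every block but the last, with final layer $L_j$, choose a ring of $L_{\le j}$ in $D_1$ and call it the {\em fence} of the block. The fence lies in the layers $j+1,\dots,j+t$.

Let $S$ be the union of the sets $B(p)$ over all fence vertices $p$. If a component $C$ of $D_1-S$ touches such a vertex $p$, then by $(\ast)$ all of $C$ is at distance less than $t$ from $p$ in $G[D_1]$. Different fences are more than $3t$ layers apart, so $C$ touches at most one fence. Let $Z$ be the union of the fences that $C$ does not touch, and let $D_2$ be the child of $(S,C,Z)$.

Suppose that $D_2$ meets $L_{\le j}$ and that the fence at $L_j$ is part of $Z$. Then $D_2$ contains no arm of $L_{\le j}$, so $D_2\subseteq L_{\le j+t-1}$ by $(\ast)$. Since $Z$ contains one of any two consecutive fences, $N[D_2]\cap D_1$ lies within four consecutive blocks. So at most $2\kappa/5$ old items have a mark that touches $D_2$.

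Call an old item $i$ {\em needed} if $N_i$ meets $D_2$. If a needed item $i$ has no mark that touches $D_2$, then $D_2$ contains no arm of $X_i$. By $(\ast)$, the item is then near every vertex of $D_2$. By~\eqref{eq:near}, the number of needed items is at most $2\kappa/5+\beta\kappa\le\kappa/2$.

\medskip\noindent{\em Step 4: forgetting.}
Keep only the needed old terminals and the terminals $T(p)$ of the three cuts. We check (F1) for $D_2$. Let $y\in N(D_2)-F$. If $y\in D$, then by Lemma~\ref{lem:cut} a terminal of one of the cuts covers $y$. Otherwise $y\in Y_T$ for some old terminal $T$. If $y\in Y'_T$ then $T$ is needed. If not, then $y$ is adjacent to some $p\in Z_1$. It then lies in $N(T(p))$ and, by (F2), in the base of $T(p)$.

So we have a $c$-frame of $D_2$. Every vertex of $\partial D_2\cap A$ is a needed item, and therefore the size of this frame is at most $\kappa/2+6c\le\kappa-1$.

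We check (F4). A vertex in a new body lies in $D$ and is not crowded. It touches no old terminal, at most $\eps\kappa/2$ vertices of $A$, and at most $6c\le\eps\kappa/2$ new items. A vertex $z$ in an old body is anticomplete to $D$. The only new items that it can touch, other than trivial terminals, are terminals $T(a)$ with $a\in A$ adjacent to $z$. Such a vertex $a$ is not in $\partial D_2$, so the count for $z$ has not increased.

If $F\cap D_2=\emptyset$, then $D_2$ is settled by (S1). Otherwise choose $v\in F\cap D_2$. For each component of $D_2-\{v\}$, the same terminals form a $c$-frame of size at most $\kappa$. It satisfies (F4), because $v$ is the only possible new item and touches no terminal. These components are smaller than $D$, so they are settled by induction. By Lemma~\ref{lem:glue} with $S=\{v\}$, the set $D_2$ is settled.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:starpoly}]
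Since $\lambda=1$ and $b$ is constant, the list of $b$-simple sets has polynomial size. Every component of $G$ has a frame with no items, so it is settled by Lemma~\ref{lem:main}. It is a region with no neighbors, so it is solved. By (S2), $V(G)$ is solved, and by (S3) the algorithm outputs the target.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichpoly}]
The hardness is part of Theorem~\ref{thm:dich}. Suppose that ${\cal F}$ excludes the $k$-claw and the $k$-paw, with $k\ge3$. The $k$-claw is twin-free and bipartite, so we may take $\lambda=1$ on ${\cal F}$. As in the proof of Theorem~\ref{thm:dich}, there is a $c'$-cheap set $S_0$ such that $G'=G-S_0$ is slim.

Run the algorithm on $G$ with all $(b+c')$-simple sets and with the bound $b+c'$. This takes polynomial time. As in that proof, (S1) and (S2) hold for the components that arise in $G'$. These are the only rules that Lemmas~\ref{lem:glue} and~\ref{lem:main} use. So every component of $G'$ is solved, and by (S2) with $S=S_0$ so is $V(G)$.
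\end{proof}

\section{Conclusion}\label{sec:conclusion}

We classified all finitely defined classes according to whether the problems of Fomin, Todinca and Villanger are tractable on them. The boundary lies well beyond tameness, and is determined by $k$-claws and $k$-paws alone. The other main application of tameness, computing treewidth, does not extend in the same way. That problem is NP-hard on co-bipartite graphs~\cite{ACP}, which contain neither the $3$-claw nor the $3$-paw.

Without a bound on the clique number we prove only a quasi-polynomial running time. Section~\ref{sec:clique} uses this bound to obtain samples of constant length and a coloring with constantly many colors. We expect that it can be dropped.

\begin{conjecture}
For every $k$, every sparse induced subgraph problem can be solved in polynomial time on graphs that contain neither the $k$-claw nor the $k$-paw as an induced subgraph.
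\end{conjecture}

By Lemma~\ref{lem:hard}, this would turn Theorem~\ref{thm:dich} into a dichotomy between polynomial time and NP-hardness for all finitely defined classes.

\end{document}
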